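\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathop{\mathbf{Pr}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\newcommand{\U}{\mathrm{U}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\normal}{\mathrm{N}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\bx}{\boldsymbol{x}}
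\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Fooling Gaussian PTFs via Dimension Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a pseudorandom generator that $\eps$-fools degree-$d$ polynomial threshold functions over $n$-dimensional Gaussian space and has seed length $O(d\log n)+\poly(d,\log(1/\eps))$. The first term is optimal. A polylogarithmic dependence on $1/\eps$ was previously known only for $d\le 2$.

The proof rests on a \emph{Small Identity Theorem}: for every low-degree polynomial map $T:\R^n\to\R^N$ there is a very smooth matrix-valued function that fixes $T$ pointwise and whose Frobenius norm is bounded independently of $n$ and $N$.
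\end{abstract}

\tableofcontents

\section{Introduction}

How many random bits does it take to imitate a Gaussian vector, if the only tests allowed are low-degree polynomial inequalities? We begin by making the question precise. A \emph{degree-$d$ polynomial threshold function} (PTF) is a function $\sign(p(x))$, where $p:\R^n\to\R$ is a polynomial of degree at most $d$. We take $\sign(0)=0$; Corollary~\ref{cor:several} shows that this convention is immaterial. A random vector $\bz$ in $\R^n$ \emph{$\eps$-fools} degree-$d$ PTFs if
\[
  \Bigl|\E[\sign(p(\bz))]-\E_{\bx\sim\normal(0,1)^n}[\sign(p(\bx))]\Bigr|\le\eps
\]
for all such $p$. A \emph{pseudorandom generator} (PRG) is a deterministic map that produces such a $\bz$ from a string of uniform bits, and the length of this string is its \emph{seed length}. We call the PRG \emph{explicit} if it outputs a rational vector in time $\poly(n,d,\log(1/\eps))$. Logarithms are to base~$2$. Here is our main result.

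\begin{theorem}\label{thm:main}
For all $n,d\ge1$ and $0<\eps\le1/2$, there is an explicit PRG that $\eps$-fools degree-$d$ PTFs over $n$-dimensional Gaussian space and has seed length
\[
  O\bigl(d\log n+d^7\log^4(d/\eps)\bigr).
\]
\end{theorem}

The best earlier bounds that are polynomial in $d$ have the form $\poly(d/\eps)\cdot\log n$~\cite{OSTK21,KM22}. Theorem~\ref{thm:main} improves the dependence on $1/\eps$ exponentially, and it reduces the coefficient of $\log n$ to $O(d)$. Every PRG needs seed length $\Omega(d\log(n/d)+\log(1/\eps))$ (Proposition~\ref{prop:lower}). So ours is optimal up to a constant factor whenever $d^6\log^4(d/\eps)\le\log n$, and up to a polynomial whenever $d\le n^{0.99}$.

Since small error is now cheap, the theorem extends at once to combinations of PTFs. (Appendix~\ref{app:omitted} has the short deduction.)

\begin{corollary}\label{cor:several}
There is an explicit PRG with seed length $O(sd\log n)+\poly(s,d,\log(1/\eps))$ that $\eps$-fools every $[-1,1]$-valued function of $s$ degree-$d$ PTFs over $n$-dimensional Gaussian space.
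\end{corollary}

\subsection{Prior work}

The first PRG for PTFs of arbitrary degree is due to Meka and Zuckerman~\cite{MZ13}. It has seed length $(d/\eps)^{O(d)}\log n$ and works over $\{\pm1\}^n$ as well. For Gaussian space, Kane~\cite{Kan11} brought this down to $2^{O(d)}\poly(1/\eps)\log n$. Later work followed two separate lines.

One line improved the dependence on $\eps$. Using his structure theorem for Gaussian polynomials~\cite{Kan12}, Kane~\cite{Kan14} achieved seed length $O_{c,d}(\eps^{-c}\log n)$ for every $c>0$, with a hidden constant of Ackermann type. For $d=2$ he obtained a polylogarithmic bound~\cite{Kan15}, and he identified the size of the decomposition in the structure theorem as the obstacle for $d>2$. For $d=1$, Kothari and Meka~\cite{KM15} gave a nearly optimal generator.

The other line improved the dependence on $d$. O'Donnell, Servedio, and Tan, with an appendix by Kane~\cite{OSTK21}, proved the bound $\poly(d/\eps)\log n$. Independently, Kelley and Meka~\cite{KM22} proved the bound $d^{O(1)}\eps^{-2}\log(1/\eps)\log(n/\eps)$. Yao and Zhao~\cite{YZ25} extended this line to functions of $s$ PTFs, with seed length $\poly(s,d,1/\eps)\log n$.

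To our knowledge, then, no generator with seed length $\poly(\log(n/\eps))$ was known even for $d=3$. Table~\ref{tab:prior} summarizes the situation. Our bound improves on~\cite{Kan15} for $d=2$. It does not improve on~\cite{KM15} for $d=1$, and we make no claim about Boolean space.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|c|}
\hline
Reference & Seed length & Degrees\\ \hline
\cite{MZ13} & $(d/\eps)^{O(d)}\cdot\log n$ & all\\ \hline
\cite{Kan11} & $2^{O(d)}\poly(1/\eps)\cdot\log n$ & all\\ \hline
\cite{Kan14} & $O_{c,d}(\eps^{-c})\cdot\log n$, for any $c>0$ & all\\ \hline
\cite{Kan15} & $O(\log^6(1/\eps)\log\log(n/\eps)\cdot\log n)$ & $d\le2$\\ \hline
\cite{KM15} & $O(\log n+\log(1/\eps)\log\log(1/\eps))$ & $d=1$\\ \hline
\cite{OSTK21} & $\poly(d/\eps)\cdot\log n$ & all\\ \hline
\cite{KM22} & $d^{O(1)}\eps^{-2}\log(1/\eps)\cdot\log(n/\eps)$ & all\\ \hline\hline
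\textbf{This work} & $O(d\log n+d^7\log^4(d/\eps))$ & all\\ \hline
\end{tabular}
\caption{Explicit PRGs for degree-$d$ PTFs over Gaussian space.}
\label{tab:prior}
\end{table}

\subsection{Motivations}

\paragraph{Estimating volumes.} Running through all seeds gives one fixed set of $n^{O(d)}\cdot2^{\poly(d,\log(1/\eps))}$ points that estimates the Gaussian volume of every region $\{x:p(x)\ge0\}$ of degree $d$ to within $\eps$. For fixed $d$ and $\eps$, De and Servedio~\cite{DS14} gave a deterministic algorithm for this estimation problem with running time $O_{d,\eps}(1)\cdot\poly(n^d)$. Theorem~\ref{thm:main} achieves the same dependence on $n$ with a point set that does not depend on $p$, and its dependence on $1/\eps$ is quasipolynomial.

\paragraph{Moment matching plus noise.} Matching $m$ moments of a Gaussian does not by itself guarantee error better than $1/\poly(m)$, even for halfspaces (see~\cite{Kan15}). It is natural to ask how much this improves once noise is added; for particular families of symmetric statistics, questions of this kind are studied in~\cite{HKK26}. Our Theorem~\ref{thm:onestep} gives an answer for all PTFs. If the moment-matching vector supplies a $\Theta(1/d^2)$ fraction of the variance and Gaussian noise supplies the rest, then $O(d^3\log^2(d/\eps))$ moments suffice for error $\eps$.

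\subsection{Our key new tool: the Small Identity Theorem}

Let $T(x)\in\R^N$ be a vector of polynomials; the example to keep in mind is $T=\nabla p$. We would like a matrix $B(x)$ that acts as the identity on $T(x)$, meaning that $B(x)T(x)=T(x)$. There are two obvious candidates. The identity matrix is perfectly smooth, but its Frobenius norm is $\sqrt N$. The orthogonal projection onto $T(x)$ has Frobenius norm~$1$, but it can vary wildly near points where $T$ is small. Our main tool says that one can always have both smoothness and small norm.

Below, $|\cdot|$ is the Frobenius norm and $\wh B(\alpha)$ is the matrix of Hermite coefficients of $B$ at $\alpha\in\N^n$.

\begin{theorem}[Small Identity Theorem]\label{thm:identity}
Let $T:\R^n\to\R^{N\times r}$ be a matrix of polynomials of degree at most $D$, and let $\delta>0$. Then there is a function $B:\R^n\to\R^{N\times N}$, square-integrable under $\normal(0,1)^n$, such that $B(x)T(x)=T(x)$ for almost every $x$ and
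\[
  \sum_{\alpha\in\N^n}(\cosh\delta)^{|\alpha|}\,|\wh B(\alpha)|^2\le r\,e^{2\delta D}.
\]
\end{theorem}

For instance, with $r=1$ and $\delta=1/D$ we get a $B$ of constant norm whose Hermite weight above level $m$ is $O(e^{-m/(3D^2)})$. Nothing depends on $n$, on $N$, or on how degenerate $T$ is. In the language of~\cite{OSTK21}, the sum above is the hypervariance of $B$ plus its squared mean. The Local Hyperconcentration Theorem of that paper bounds hypervariance near \emph{most} points, and the exceptional points have inverse-polynomial measure. Theorem~\ref{thm:identity} has no exceptional set of positive measure, and this is what allows exponentially small error.

The proof is a dimension count. Among vectors $a(x)$ of polynomials of degree at most $j$, the condition $T^\top a=0$ imposes at most $r\binom{n+j+D}{n}$ linear constraints, however large $N$ is. We average this bound over $j$ with geometric weights, which bounds the Hilbert--Schmidt norm of a certain operator. Mehler's formula then converts the operator into the function $B$.

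Counting dimensions of spaces of low-degree polynomials is an old technique, going back in complexity theory to Smolensky~\cite{Smo87}. It has recently led to exponential correlation bounds for polynomials~\cite{CHL26}. The closest use that we know is the argument, attributed to GPT-6 Pro, that Grebennikov~\cite{Gre26} presents for the total influence of rational functions on the Boolean cube. It too bounds a Hilbert--Schmidt norm by a rank and then sums over degrees. According to~\cite{Gre26}, OpenAI's proof of the Gotsman--Linial conjecture~\cite{Ope26} is based on related ideas. Our passage from an operator to a function is modeled on Berezin's symbols~\cite{Ber72}, and the weighted trace we bound is in the spirit of Arveson's curvature invariant~\cite{Arv00}. We use no results from these papers.

\subsection{Overview of the PRG framework}

\paragraph{Kane's generator.} The core of our PRG is the generator of Kane~\cite{Kan14,Kan15}: a sum of independent moment-matching vectors with geometrically decreasing weights. As he showed, its analysis reduces to a single step. One has to prove that $t\by+\sqrt{1-t^2}\,\bx$ fools PTFs, where $\by$ matches moments and $\bx$ is truly Gaussian. The seed length is polynomial in $1/t$ and in the number of moments. Thus we need error $2^{-k}$ with both of these quantities at most $\poly(d,k)$.

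\paragraph{One step.} As in~\cite{MZ13}, we first replace $\sign(p)$ by $f=\psi(p)$ for a smooth function $\psi$. We then expand $\E_{\bx}[f(t\by+\sqrt{1-t^2}\,\bx)]$ to order $k$ in $t$. The Taylor polynomial has low degree in $\by$, so only the remainder matters. The remainder involves $\nabla^kf$, and the derivatives of $\psi$ are enormous.

The standard remedy, from Malliavin calculus~\cite{Nua06}, is to integrate by parts in $\bx$. Consider the case $k=1$. Integrating $\ip{\nabla f}{\by}$ by parts directly produces the weight $\ip{\bx}{\by}$, which has size $\sqrt n$. But if $B\nabla p=\nabla p$, then $\ip{\nabla f}{\by}=\ip{\nabla f}{B^\top\by}$, and $B^\top\by$ typically has length only about $|B|$. The classical choice of $B$ is the projection onto $\nabla p$, whose singularities must then be cut away. We use the $B$ from Theorem~\ref{thm:identity} instead. It is so smooth that we may truncate it to a polynomial, and the resulting weight is a low-degree polynomial in $\by$, which moment matching controls.

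The case of general $k$ is no harder. By the chain rule, the list $(f,\nabla f,\dots,\nabla^kf)$ lies in the span of just $k+1$ polynomial vectors, so one application of Theorem~\ref{thm:identity} suffices.

\paragraph{Reducing the dimension.} So far the seed length is $\poly(d,\log(1/\eps))\cdot\log n$. To make the dependence on $n$ additive, we first reduce the dimension to $(d/\eps)^{O(d)}$ with a random matrix that matches only $O(d)$ moments. Random projections were used in a similar way for halfspaces in~\cite{KM15}, and for correlations between Gaussian polynomials in~\cite{GKR18}.

\section{The high-level structure of the proof}\label{sec:structure}

Throughout, $\bx$ is a standard Gaussian vector, independent of everything else, and $\|q\|_2=\E[q(\bx)^2]^{1/2}$. For $0<\beta\le1$ we put
\[
  \tau_\beta=\bigl(\beta/(C_{\mathrm{CW}}\,d)\bigr)^d,
\]
where $C_{\mathrm{CW}}$ is the constant in the Carbery--Wright inequality (Theorem~\ref{thm:CW}). Thus $\Pr[|p(\bx)|\le\tau_\beta]\le\beta$ whenever $\deg p\le d$ and $\|p\|_2=1$.

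We use the following form of approximate moment matching.

\begin{definition}\label{def:design}
A random vector $\by$ in $\R^n$ is an \emph{$(m,\eta)$-design} if every polynomial $q$ of degree at most $m$ satisfies
\[
  \text{(i)}\ \ \bigl|\E[q(\by)]-\E[q(\bx)]\bigr|\le\eta\|q\|_2,
  \qquad\qquad
  \text{(ii)}\ \ \E[q(\by)^2]\le(1+\eta)\|q\|_2^2 .
\]
\end{definition}

A vector of $2m$-wise independent Gaussians is an $(m,0)$-design. The discrete version below is routine, and we prove it in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:design}
For $n,m\ge1$ and $0<\eta\le1$, an $(m,\eta)$-design supported in $\mathbb{Q}^n$ can be sampled from $O(m\log(2nm/\eta))$ uniform bits in time $\poly(n,m,\log(2/\eta))$.
\end{lemma}

Most of our work goes into the next statement.

\begin{theorem}[One step of the Replacement Method]\label{thm:onestep}
There is a universal integer $C_0$ for which the following holds. Let $k\ge\log(2d)$ be an integer, let $0<t\le1/(80d)$, and let $\by$ be a $(C_0d^3k^2,\,2^{-k})$-design. Then $t\by+\sqrt{1-t^2}\,\bx$ fools degree-$d$ PTFs with error at most $5\cdot2^{-k}$.
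\end{theorem}

We will also need to know that a PRG tolerates small perturbations.

\begin{lemma}\label{lem:perturb}
Suppose $\bz$ $\eps$-fools degree-$d$ PTFs. Let $\deg p\le d$ and $\|p\|_2=1$, and let $\bz'$ be jointly distributed with $\bz$ so that $\Pr[|p(\bz')-p(\bz)|>\tau_\beta]\le\beta$. Then $|\E[\sign(p(\bz'))]-\E[\sign(p(\bx))]|\le\eps+4\beta$.
\end{lemma}

\begin{proof}
We have
\[
  \E[\sign(p(\bz'))]\le\E[\sign(p(\bz)+\tau_\beta)]+2\beta
  \le\E[\sign(p(\bx)+\tau_\beta)]+\eps+2\beta
  \le\E[\sign(p(\bx))]+\eps+4\beta .
\]
The same argument for $-p$ gives the lower bound.
\end{proof}

Iterating Theorem~\ref{thm:onestep}, following~\cite{Kan14,Kan15}, already gives a polylogarithmic seed length.

\begin{theorem}[A weighted sum of designs fools PTFs]\label{thm:sum}
For all $n,d\ge1$ and $0<\eps\le1/2$, there is an explicit PRG that $\eps$-fools degree-$d$ PTFs on $\R^n$ with seed length $O(d^6\log^3(d/\eps)\log(nd/\eps))$.
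\end{theorem}

\begin{proof}
Let $u=1/(160d)$, $t=2u/(1+u^2)$ and $c=(1-u^2)/(1+u^2)$. These numbers are rational, $t^2+c^2=1$, and $1/(81d)\le t\le1/(80d)$. Let $\beta=\eps/8$. Since $c^{2L}\le e^{-L/(81d)^2}$, we can fix $L=O(d^3\log(d/\eps))$ with $6d\,c^{2L}\le\beta\tau_\beta^2$. Set
\[
  k=\lceil\log(20(L+1)d/\eps)\rceil=O(\log(d/\eps)).
\]
Draw independent $(C_0d^3k^2,2^{-k})$-designs $\by_1,\dots,\by_{L+1}$ using Lemma~\ref{lem:design}, and output
\[
  \bw=t\sum_{i=1}^Lc^{i-1}\by_i+c^L\by_{L+1}.
\]
The seed length and running time are as claimed.

For $0\le j\le L$, define the hybrid $\bw_j=t\sum_{i\le j}c^{i-1}\by_i+c^j\bx$, so that $\bw_0=\bx$. For $j\ge1$, with $\bv=t\sum_{i<j}c^{i-1}\by_i$, we have
\[
  \bw_{j-1}=\bv+c^{j-1}\bx,\qquad \bw_j=\bv+c^{j-1}(t\by_j+c\bx).
\]
Condition on $\bv$ and apply Theorem~\ref{thm:onestep} to the polynomial $x\mapsto p(\bv+c^{j-1}x)$. Summing over $j$, we find that $\bw_L$ fools degree-$d$ PTFs with error $5L2^{-k}\le\eps/4$.

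It remains to compare $\bw$ with $\bw_L$. We may assume $\|p\|_2=1$. The difference $p(\bw)-p(\bw_L)$ has degree at most $d$ in each $\by_i$. By property (ii), replacing the $\by_i$ by Gaussians one at a time loses a factor of at most $(1+2^{-k})^{L+1}\le e$ in its second moment. After the replacement, $\bw$ and $\bw_L$ are $(1-c^{2L})$-correlated standard Gaussians. So by~\eqref{eq:stab} below,
\[
  \E[(p(\bw)-p(\bw_L))^2]\le2e\sum_\alpha\bigl(1-(1-c^{2L})^{|\alpha|}\bigr)\wh p(\alpha)^2\le6d\,c^{2L}\le\beta\tau_\beta^2 .
\]
By Markov's inequality and Lemma~\ref{lem:perturb}, the error of $\bw$ is at most $\eps/4+4\beta<\eps$.
\end{proof}

The last ingredient removes the dependence on $n$ from the main part of the seed.

\begin{theorem}[Dimension reduction]\label{thm:reduce}
There is a universal constant $C$ for which the following holds. Let $0<\eps\le1/2$ and $M\ge(Cd/\eps)^{6d}$. Let $\bG$ be a random $n\times M$ matrix that is a $(2d,1)$-design in $\R^{nM}$, and let $\bu$ be an independent uniformly random unit vector in $\R^M$. Then $\bG\bu$ $\eps$-fools degree-$d$ PTFs.
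\end{theorem}

Granting these statements, we can prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M=\lceil(4Cd/\eps)^{6d}\rceil$, so that $\log M=O(d\log(d/\eps))$. If $n\le M$, then Theorem~\ref{thm:sum} gives seed length $O(d^7\log^4(d/\eps))$ and we are done. Suppose $n>M$. Draw $\bG$ as in Theorem~\ref{thm:reduce}; by Lemma~\ref{lem:design} this takes $O(d\log n)$ bits. Independently, use Theorem~\ref{thm:sum} to draw $\bw\in\R^M$ that fools degree-$3d$ PTFs with error $\eps'=\eps/20$; this takes $O(d^7\log^4(d/\eps))$ bits. Let
\[
  \bz=\bG\bw/|\bw|\qquad(\text{and }\bz=0\text{ if }\bw=0).
\]

Fix $p$ and an outcome $G$ of $\bG$. Splitting $u\mapsto p(Gu)$ into homogeneous parts, we get polynomials $a,b$ with $\deg a\le d$ and $\deg b\le d-1$ such that
\[
  |w|^d\,p(Gw/|w|)=a(w)+|w|\,b(w)\qquad\text{for }w\ne0 .
\]
Let $q=a^2-|w|^2b^2$, a polynomial of degree at most $2d$. By considering the three possible signs of $q$, we see that for $w\neq0$,
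\[
  \sign\bigl(p(Gw/|w|)\bigr)=\tfrac12\bigl(\sign(a)+\sign(b)+\sign(aq)-\sign(bq)\bigr).
\]
The right side is at most $2$ in magnitude, and $\bw$ fools it with error $2\eps'$. Also $\Pr[\bw=0]\le\eps'$, because $\bw$ fools $\sign(|w|^2)$. A normalized Gaussian vector is uniform on the sphere, so $\E[\sign(p(\bz))]$ is within $5\eps'=\eps/4$ of $\E[\sign(p(\bG\bu))]$. By Theorem~\ref{thm:reduce}, $\bz$ fools degree-$d$ PTFs with error $\eps/2$.

Finally we make the output rational. The coordinates of $\bz$ have magnitude at most $2^{\poly(n,d,\log(1/\eps))}$, and a degree-$d$ polynomial with $\|p\|_2=1$ has at most $(n+1)^d$ coefficients, each of magnitude at most $(2nd)^{O(d)}$. So rounding $\bz$ to $\poly(n,d,\log(1/\eps))$ bits changes the value of every such $p$ by at most $\tau_{\eps/8}$. By Lemma~\ref{lem:perturb}, the rounded vector has error at most $\eps$.
\end{proof}

After collecting preliminaries in Section~\ref{sec:prelim}, we prove Theorem~\ref{thm:identity} in Section~\ref{sec:identity}, Theorem~\ref{thm:onestep} in Section~\ref{sec:onestep}, and Theorem~\ref{thm:reduce} in Section~\ref{sec:reduce}.

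\section{Probabilistic preliminaries}\label{sec:prelim}

The material in this section is standard; see \cite[Ch.~11]{OD14} and~\cite{Jan97}. Random variables are in boldface. For vectors, matrices and tensors, $\ip{\cdot}{\cdot}$ is the entrywise inner product and $|\cdot|$ is the associated norm. For a function $g$ with such values, $\|g\|_q=\E[|g(\bx)|^q]^{1/q}$. We write $L^q$ for the Gaussian $L^q$ space. Polynomials are dense in it for $1\le q<\infty$.

\subsection{Hermite expansions and derivatives}

Let $(h_\alpha)_{\alpha\in\N^n}$ be the orthonormal Hermite basis of $L^2$, and let $|\alpha|=\sum_i\alpha_i$. We write $g=\sum_\alpha\wh g(\alpha)h_\alpha$, entrywise if $g$ is not scalar. The part of this sum with $|\alpha|=\ell$ is $g^{=\ell}$, and $g^{\le\ell}$, $g^{>\ell}$ are defined likewise. If $g=g^{=\ell}$, we say that $g$ lies \emph{at level $\ell$}. Equivalently, $g$ has degree at most $\ell$ and is orthogonal to all polynomials of lower degree. In particular, levels are preserved by orthogonal changes of variables.

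We write $\nabla^jf\in\R^{n^j}$ for the tensor of $j$th partial derivatives. Call $f$ \emph{$j$-tame} if it is $C^j$ and its derivatives of orders $0,\dots,j$ grow at most polynomially. The operator $\partial_i^*=x_i-\partial_i$ is the adjoint of $\partial_i$ in $L^2$, and $\partial_i^*h_\alpha=\sqrt{\alpha_i+1}\,h_{\alpha+e_i}$. It follows that for $j$-tame $f$ and $g$,
\begin{equation}\label{eq:dirichlet}
  \E\ip{\nabla^jf}{\nabla^jg}=\sum_\alpha|\alpha|(|\alpha|-1)\cdots(|\alpha|-j+1)\,\wh f(\alpha)\wh g(\alpha).
\end{equation}
In particular, $\|\nabla^jg\|_2\le m^{j/2}\|g\|_2$ if $\deg g\le m$.

For a polynomial map $V:\R^n\to\R^{n^j}$, define $\nabla^{*j}V=\sum_{i_1,\dots,i_j}\partial^*_{i_1}\cdots\partial^*_{i_j}V_{i_1\dots i_j}$. Integration by parts gives, for $j$-tame $f$,
\begin{equation}\label{eq:ibp}
  \E\ip{\nabla^jf}{V}=\E[f\cdot\nabla^{*j}V].
\end{equation}

\begin{fact}\label{fact:div}
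If $V$ lies at level $\ell$, then $\nabla^{*j}V$ lies at level $\ell+j$ and $\|\nabla^{*j}V\|_2^2\le(\ell+j)^j\|V\|_2^2$. The same holds when $V$ depends on further Gaussian variables and $\nabla^{*j}$ acts only on the original ones.
\end{fact}

\begin{proof}
Each $\partial_i^*$ raises the level by one. For $W=\nabla^{*j}V$ we have $\|W\|_2^2=\E\ip{\nabla^jW}{V}\le(\ell+j)^{j/2}\|W\|_2\|V\|_2$. For the last sentence, pad $V$ with zero entries.
\end{proof}

The \emph{Hermite tensor} is $H_k(z)=(-1)^ke^{|z|^2/2}\,\nabla^ke^{-|z|^2/2}\in\R^{n^k}$. Its $(i_1,\dots,i_k)$ entry is $\sqrt{\alpha!}\,h_\alpha(z)$, where $\alpha$ records the multiplicities of the indices. So $H_k$ lies at level $k$. Each $\alpha$ arises from $k!/\alpha!$ index tuples, so Cauchy--Schwarz gives, for every fixed matrix $A$ with $n^k$ rows,
\begin{equation}\label{eq:Hk}
  \E\bigl[|A^\top H_k(\bx)|^2\bigr]\le k!\,|A|^2 .
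\end{equation}

\subsection{Noise, Mehler's formula, and hypercontractivity}

For $0\le\rho<1$, the noise operator is $\U_\rho g(y)=\E[g(\rho y+\sqrt{1-\rho^2}\,\bx)]$. It satisfies $\U_\rho h_\alpha=\rho^{|\alpha|}h_\alpha$. Hence for $\rho$-correlated standard Gaussian vectors $\bx,\bx'$,
\begin{equation}\label{eq:stab}
  \E[g(\bx)g'(\bx')]=\sum_\alpha\rho^{|\alpha|}\,\wh g(\alpha)\wh{g'}(\alpha).
\end{equation}
The density of $\rho y+\sqrt{1-\rho^2}\,\bx$ with respect to $\normal(0,1)^n$ is $z\mapsto K_\rho(z,y)$, where
\begin{equation}\label{eq:mehler}
  K_\rho(z,y)=(1-\rho^2)^{-n/2}\exp\Bigl(\frac{2\rho\ip zy-\rho^2(|z|^2+|y|^2)}{2(1-\rho^2)}\Bigr)=\sum_\alpha\rho^{|\alpha|}h_\alpha(z)h_\alpha(y).
\end{equation}
The second equality is Mehler's formula.

\begin{theorem}[Hypercontractivity]\label{thm:hyper}
For $q\ge2$ and $g\in L^2$, we have $\|g\|_q^2\le\sum_\alpha(q-1)^{|\alpha|}|\wh g(\alpha)|^2$. In particular, $\|g\|_q\le(q-1)^{m/2}\|g\|_2$ if $\deg g\le m$.
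\end{theorem}

This holds for vector-valued $g$ too, because $\|g\|_q^2\le\sum_i\|g_i\|_q^2$ by Minkowski's inequality.

\subsection{Anticoncentration and mollification}

\begin{theorem}[Carbery--Wright~\cite{CW01}]\label{thm:CW}
There is a universal constant $C_{\mathrm{CW}}\ge1$ such that $\Pr[|p(\bx)|\le\tau\|p\|_2]\le C_{\mathrm{CW}}\,d\,\tau^{1/d}$ for all $\tau>0$ and all nonzero $p$ of degree at most $d$.
\end{theorem}

\begin{fact}\label{fact:psi}
For $k\ge1$ and $\tau>0$, there is a $C^k$ function $\psi:\R\to[-1,1]$ with $\psi\ge\sign$ everywhere, $\psi=\sign$ outside $[-\tau,\tau]$, and $|\psi^{(j)}|\le(2(k+1)/\tau)^j$ for $0\le j\le k$.
\end{fact}

\begin{proof}
Let $\psi(u)=\E[\sign(u+\bv_0+\dots+\bv_k)]$, with the $\bv_i$ independent and uniform on $[0,\tau/(k+1)]$. Each derivative turns one of the averages into a difference quotient.
\end{proof}

This lets us pass from $\sign$ to $\psi$. Suppose $\deg p\le d$ and $\|p\|_2=1$, and take $\tau=\tau_\beta$. Then for any random vector $\bz$,
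\begin{equation}\label{eq:mollify}
  \E[\sign(p(\bz))]-\E[\sign(p(\bx))]\le\E[\psi(p(\bz))]-\E[\psi(p(\bx))]+2\beta .
\end{equation}
An upper bound on the left side for all $p$ gives a two-sided bound, since we may replace $p$ by $-p$.

\section{The Small Identity Theorem: Proof of Theorem~\ref{thm:identity}}\label{sec:identity}

The plan is to represent matrix-valued functions as operators. In this representation the constant function $I$ has squared norm $N$. We will discard the part of it that is irrelevant to $T$, show that what remains has small norm, and convert the remainder back into a function.

Throughout this section,
\[
  \kappa=e^{-\delta},\qquad v=\frac{1+\kappa^2}{1-\kappa^2}=\coth\delta,\qquad\wt g(x)=g(x/\sqrt v).
\]
We work in the Hilbert space $\mathcal H=(L^2)^N$, which has the orthonormal basis $\{h_\beta e_i\}$. The Hilbert--Schmidt inner product of operators on $\mathcal H$ is written $\ip{\cdot}{\cdot}_\HS$.

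\subsection{Turning functions into operators}

For an $N\times N$ matrix $F$ of polynomials, define the operator $\Op(F)$ on polynomial vectors $a\in\mathcal H$ by
\[
  \Op(F)\,a=(1-\kappa^2)^{n/2}\,\U_{\sqrt\kappa}\bigl(\wt F\cdot\U_{\sqrt\kappa}\,a\bigr).
\]
Note that $\Op$ is linear and that $\Op(I)=(1-\kappa^2)^{n/2}\U_\kappa$.

\begin{lemma}\label{lem:op}
Each $\Op(F)$ extends to a Hilbert--Schmidt operator on $\mathcal H$, and
\[
  \ip{\Op(F)}{\Op(F')}_\HS=\sum_\alpha(\cosh\delta)^{-|\alpha|}\,\ip{\wh F(\alpha)}{\wh{F'}(\alpha)}.
\]
\end{lemma}

\begin{proof}
Both sides are sums over the $N^2$ positions in the matrix, so we may assume $N=1$. The $(\beta,\beta')$ entry of $\Op(F)$ in the Hermite basis is
\[
  (1-\kappa^2)^{n/2}\,\kappa^{(|\beta|+|\beta'|)/2}\,\E[\wt F\,h_\beta h_{\beta'}].
\]
Since $x_i=\partial_i+\partial_i^*$, the norm $\|\wt Fh_\beta\|_2$ grows at most polynomially in $|\beta|$. So these entries are square-summable. For the same reason, the two series
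\begin{align*}
  \wt F(x)K_\kappa(x,y)&=\sum_\beta\kappa^{|\beta|}\,\wt F(x)h_\beta(x)\,h_\beta(y),\\
  \wt{F'}(y)K_\kappa(x,y)&=\sum_{\beta'}\kappa^{|\beta'|}\,h_{\beta'}(x)\,\wt{F'}(y)h_{\beta'}(y)
\end{align*}
converge absolutely in the Gaussian $L^2$ space on $\R^{2n}$. Taking their inner product term by term gives
\begin{equation}\label{eq:opip}
  \ip{\Op(F)}{\Op(F')}_\HS=(1-\kappa^2)^n\,\E\bigl[\wt F(\bx)\,\wt{F'}(\bx')\,K_\kappa(\bx,\bx')^2\bigr],
\end{equation}
where $\bx,\bx'$ are independent standard Gaussians.

By~\eqref{eq:mehler}, the product of $(1-\kappa^2)^nK_\kappa(x,y)^2$ with the standard Gaussian density on $\R^{2n}$ is
\[
  (2\pi)^{-n}\exp\Bigl(-\tfrac12\bigl(v|x|^2-2w\ip xy+v|y|^2\bigr)\Bigr),
  \qquad\text{where }w=\frac{2\kappa}{1-\kappa^2}=\frac1{\sinh\delta}.
\]
As $v^2-w^2=1$, this is the probability density of $n$ independent centered Gaussian pairs $(x_i,y_i)$, each with covariance matrix $\bigl(\begin{smallmatrix}v&w\\w&v\end{smallmatrix}\bigr)$. Under this density, $x/\sqrt v$ and $y/\sqrt v$ are standard Gaussian vectors with correlation $w/v=1/\cosh\delta$. The lemma now follows from~\eqref{eq:opip} and~\eqref{eq:stab}.
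\end{proof}

\subsection{Counting dimensions}

Let $\mathcal S$ be the space of polynomial vectors $a\in\mathcal H$ for which $\wt T^\top\U_{\sqrt\kappa}\,a$ is identically zero. Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto $\mathcal S^\perp$, and define
\[
  \Gamma=\Op(I)\,\Pi .
\]

\begin{lemma}\label{lem:count}
We have $\|\Gamma\|_\HS^2\le r\,e^{2\delta D}$.
\end{lemma}

\begin{proof}
Let $\mathcal P_j$ be the space of polynomials of degree at most $j$, which has dimension $\binom{n+j}{n}$. The linear map $a\mapsto\wt T^\top\U_{\sqrt\kappa}\,a$ sends $\mathcal P_j^N$ into $\mathcal P_{j+D}^r$, and $\Pi$ vanishes on its kernel. So the restriction of $\Pi$ to $\mathcal P_j^N$ has rank at most $r\binom{n+j+D}{n}$. Its operator norm is at most $1$, so its squared Hilbert--Schmidt norm is at most its rank:
\[
  \sum_{i=1}^N\sum_{|\beta|\le j}\|\Pi(h_\beta e_i)\|_2^2\le r\binom{n+j+D}{n}.
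\]
The adjoint of $\Gamma$ is $(1-\kappa^2)^{n/2}\,\Pi\,\U_\kappa$, and $\kappa^{2|\beta|}=(1-\kappa^2)\sum_{j\ge|\beta|}\kappa^{2j}$. Therefore
\begin{align*}
  \|\Gamma\|_\HS^2
  &=(1-\kappa^2)^n\sum_{i,\beta}\kappa^{2|\beta|}\,\|\Pi(h_\beta e_i)\|_2^2
  \;\le\;r\,(1-\kappa^2)^{n+1}\sum_{j\ge0}\kappa^{2j}\binom{n+j+D}{n}\\
  &\le r\,\kappa^{-2D}\,(1-\kappa^2)^{n+1}\sum_{j\ge0}\kappa^{2j}\binom{n+j}{n}\;=\;r\,\kappa^{-2D}.\qedhere
\end{align*}
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Define $B$ through its Hermite coefficients:
\[
  \wh B(\alpha)_{ij}=\ip{\Gamma}{\Op(h_\alpha\,e_ie_j^\top)}_\HS .
\]
By Lemma~\ref{lem:op}, the operators $(\cosh\delta)^{|\alpha|/2}\Op(h_\alpha e_ie_j^\top)$ are orthonormal. Bessel's inequality and Lemma~\ref{lem:count} give
\[
  \sum_\alpha(\cosh\delta)^{|\alpha|}\,|\wh B(\alpha)|^2\le\|\Gamma\|_\HS^2\le r\,e^{2\delta D}.
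\]
In particular $B\in L^2$. By linearity, $\E\ip BF=\ip{\Gamma}{\Op(F)}_\HS$ for every polynomial matrix $F$.

Now let $Q$ be any $N\times r$ matrix of polynomials, and take $F=QT^\top$. The operator $\Op(F)$ vanishes on $\mathcal S$. Being bounded, it vanishes on the closure of $\mathcal S$, so $\Op(F)\Pi=\Op(F)$. Hence
\[
  \E\ip BF=\ip{\Op(I)\Pi}{\Op(F)}_\HS=\ip{\Op(I)}{\Op(F)\Pi}_\HS=\ip{\Op(I)}{\Op(F)}_\HS=\E[\tr F],
\]
where the last step is Lemma~\ref{lem:op}. Since $\ip B{QT^\top}=\ip{BT}Q$ and $\tr(QT^\top)=\ip TQ$, this says that $\E\ip{BT-T}Q=0$ for every polynomial matrix $Q$. By H\"older's inequality $BT-T\in L^{3/2}$, and polynomials are dense in $L^3$. So $BT=T$ almost everywhere.
\end{proof}

What we will use is the following polynomial version.

\begin{corollary}\label{cor:poly}
Let $d,k,m\ge1$, and let $T$ be an $N\times(k+1)$ matrix of polynomials of degree at most $kd$. Then there is an $N\times N$ matrix $A$ of polynomials of degree at most $m$ such that
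\begin{align}
  \sum_{\ell\ge0}e^{\ell/(3d^2)}\,\|A^{=\ell}\|_2^2&\le(2e^2)^k,\label{eq:Asmall}\\
  \|T-AT\|_2&\le(20d)^{kd}\,e^{-m/(12d^2)}\,\|T\|_2.\label{eq:Aclose}
\end{align}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:identity} with $\delta=1/d$, and let $A=B^{\le m}$. We have $\cosh(1/d)\ge1+\frac1{2d^2}\ge e^{1/(3d^2)}$ and $(k+1)e^{2k}\le(2e^2)^k$. So~\eqref{eq:Asmall} holds for $B$, and hence for $A$.

Next, $T-AT=B^{>m}T$ almost everywhere. Let $q=2+\frac1{6d^2}$ and $q'=2+24d^2$, so that $\frac1q+\frac1{q'}=\frac12$. By Theorem~\ref{thm:hyper},
\[
  \|B^{>m}\|_q^2\le\sum_{\ell>m}e^{\ell/(6d^2)}\|B^{=\ell}\|_2^2\le e^{-m/(6d^2)}(2e^2)^k,
  \qquad
  \|T\|_{q'}\le(5d)^{kd}\|T\|_2 .
\]
Since $2e^2\le16$, H\"older's inequality gives~\eqref{eq:Aclose}.
\end{proof}

\section{Proof of Theorem~\ref{thm:onestep}: one step of the Replacement Method}\label{sec:onestep}

Fix $d$, $k$, $t$ and $\by$ as in the theorem, and fix $p$ of degree at most $d$ with $\|p\|_2=1$. Let $\psi$ be given by Fact~\ref{fact:psi} with $\tau=\tau_{2^{-k}}$, and set $f=\psi\circ p$. This function is $k$-tame and $|f|\le1$. By~\eqref{eq:mollify}, it suffices to show that
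\begin{equation}\label{eq:goal}
  \bigl|\E[\U_tf(\by)]-\E[f(\bx)]\bigr|\le3\cdot2^{-k}.
\end{equation}
All constants hidden by $O(\cdot)$ in this section are universal and do not depend on $C_0$. Since $d\le2^k$, we have $1/\tau\le2^{O(kd)}$. So the vector
\[
  \Psi(x)=\bigl(\psi^{(i)}(p(x))\bigr)_{0\le i\le k}\in\R^{k+1}
\]
satisfies $\sup_x|\Psi(x)|\le2^{O(k^2d)}$.

\subsection{Applying the Small Identity Theorem to the derivatives of $f$}

For $0\le j\le k$, the chain rule gives $\nabla^jf=\sum_{i=0}^k\psi^{(i)}(p)\,T_{j,i}$. Here $T_{0,0}=1$, $T_{j,i}=0$ unless $0\le i\le j$, and
\[
  T_{j+1,i}=\nabla T_{j,i}+\nabla p\otimes T_{j,i-1}.
\]
Each $T_{j,i}$ is a polynomial map into $\R^{n^j}$ of degree at most $jd\le kd$. By~\eqref{eq:dirichlet}, Cauchy--Schwarz and Theorem~\ref{thm:hyper},
\[
  \|T_{j+1,i}\|_2\le\sqrt{kd}\,\|T_{j,i}\|_2+\|\nabla p\|_4\|T_{j,i-1}\|_4\le2^{O(kd)}\max_{i'}\|T_{j,i'}\|_2 .
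\]
Let $N=\sum_{j=0}^kn^j$, and let $T$ be the $N\times(k+1)$ matrix whose blocks are the $T_{j,i}$. Then $\|T\|_2\le2^{O(k^2d)}$, and $T\Psi$ is the column vector obtained by stacking $f,\nabla f,\dots,\nabla^kf$.

Apply Corollary~\ref{cor:poly} to $T$ with $m=C_1d^3k^2$. By~\eqref{eq:Aclose}, we can choose the universal integer $C_1$ so large that the resulting matrix $A$ satisfies
\begin{equation}\label{eq:tiny}
  2^k\sqrt{2\,k!}\cdot\sup_x|\Psi(x)|\cdot\|T-AT\|_2\le1 .
\end{equation}
We set $C_0=C_1+2$. The last $n^k$ rows of the identity $T\Psi=A\,T\Psi+(T-AT)\Psi$ read
\begin{equation}\label{eq:jet}
  \nabla^kf=\sum_{j=0}^kA_j\nabla^jf+R\,\Psi ,
\end{equation}
where $A_j$ is an $n^k\times n^j$ submatrix of $A$, and $R$ is an $n^k\times(k+1)$ submatrix of $T-AT$.

\subsection{Differentiating in the noise rate}

Fix $y\in\R^n$. By~\eqref{eq:mehler}, for $0\le s<1$,
\begin{equation}\label{eq:series}
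  \U_sf(y)=\E[f(\bx)K_s(\bx,y)]=\sum_{j\ge0}s^jf^{=j}(y).
\end{equation}
Thus $\U_sf(y)$ is a convergent power series in $s$. For $0<s<1$ and $x\in\R^n$, we use the notation
\[
  c=\sqrt{1-s^2},\qquad z=sy+cx,\qquad z'=cy-sx .
\]
The map $(x,y)\mapsto(z,z')$ is orthogonal. We write $\bz,\bz'$ for the values of $z,z'$ at $x=\bx$.

\begin{lemma}\label{lem:derivative}
For $0<s<1$ and every $y$, we have $\dfrac{\partial^k}{\partial s^k}\U_sf(y)=c^{-k}\,\E_{\bx}\ip{\nabla^kf(\bz)}{H_k(\bz')}$.
\end{lemma}

\begin{proof}
Let $g(z)=K_s(z,y)$. It is $k$-tame, and $\wh g(\alpha)=s^{|\alpha|}h_\alpha(y)$. By~\eqref{eq:series} and~\eqref{eq:dirichlet},
\[
  s^k\frac{\partial^k}{\partial s^k}\U_sf(y)=\sum_\alpha|\alpha|(|\alpha|-1)\cdots(|\alpha|-k+1)\,\wh f(\alpha)\wh g(\alpha)=\E\ip{\nabla^kf}{\nabla^kg}.
\]
We can rewrite~\eqref{eq:mehler} as $g(z)=c^{-n}e^{|y|^2/2}\exp(-|y-sz|^2/(2c^2))$. So by the definition of $H_k$,
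\[
  \nabla^kg(z)=(s/c)^k\,H_k\bigl((y-sz)/c\bigr)\,g(z).
\]
Finally, $g$ is the density of $\bz$ with respect to $\normal(0,1)^n$, and $(y-s\bz)/c=\bz'$.
\end{proof}

\subsection{Bounding the $k$th derivative}

The next lemma is the heart of the argument. Its bound does not involve $n$ or $\tau$.

\begin{lemma}\label{lem:remainder}
For $0<s\le1/2$, we have $\displaystyle\E_{\by}\Bigl|\frac{\partial^k}{\partial s^k}\U_sf(\by)\Bigr|\le2\,k!\,(40d)^k$.
\end{lemma}

\begin{proof}
Define the following polynomials in $(x,y)$:
\[
  V_j=A_j(z)^\top H_k(z'),\qquad W_j=\nabla_x^{*j}V_j,\qquad W_*=R(z)^\top H_k(z').
\]
Here $0\le j\le k$, and $\nabla_x^{*j}$ acts only on the variables $x$. By~\eqref{eq:jet},
\[
  \ip{\nabla^kf(z)}{H_k(z')}=\sum_{j=0}^k\ip{\nabla^jf(z)}{V_j}+\ip{\Psi(z)}{W_*}.
\]
For fixed $y$, the $j$th derivative of $x\mapsto f(z)$ is $c^j\nabla^jf(z)$. So~\eqref{eq:ibp} gives
\[
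  \E_{\bx}\ip{\nabla^jf(\bz)}{V_j(\bx,y)}=c^{-j}\E_{\bx}[f(\bz)\,W_j(\bx,y)].
\]
Using Lemma~\ref{lem:derivative}, $|f|\le1$ and $c^{-2}\le4/3$, we obtain for every $y$ that
\begin{equation}\label{eq:pointwise}
  \Bigl|\frac{\partial^k}{\partial s^k}\U_sf(y)\Bigr|\le\Bigl(\frac43\Bigr)^k\sum_{j=0}^k\E_{\bx}|W_j(\bx,y)|+2^k\sup|\Psi|\cdot\E_{\bx}|W_*(\bx,y)| .
\end{equation}

Each $W\in\{W_0,\dots,W_k,W_*\}$ has degree at most $m+kd+k\le C_0d^3k^2$ in $y$. Apply Cauchy--Schwarz, and then property (ii) of designs for each fixed $x$ and each coordinate of $W$. This gives
\begin{equation}\label{eq:transfer}
  \E_{\bx,\by}|W(\bx,\by)|\le\sqrt2\,\|W\|_2,
\end{equation}
where the norm on the right is under the standard Gaussian measure on $\R^{2n}$. Under that measure, $z$ and $z'$ are independent standard Gaussians.

For $W_*$, inequality~\eqref{eq:Hk} gives $\|W_*\|_2\le\sqrt{k!}\,\|T-AT\|_2$. So by~\eqref{eq:transfer} and~\eqref{eq:tiny}, the last term of~\eqref{eq:pointwise} has expectation at most $1$ at $y=\by$.

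For $W_j$, write $V_j=\sum_\ell A_j^{=\ell}(z)^\top H_k(z')$. The $\ell$th summand lies at level $\ell+k$ in the variables $(z,z')$, and therefore also in the variables $(x,y)$. By~\eqref{eq:Hk}, its squared norm is at most $k!\,\|A^{=\ell}\|_2^2$. Fact~\ref{fact:div} and the orthogonality of distinct levels now give
\[
  \|W_j\|_2^2\le k!\sum_\ell(\ell+2k)^k\,\|A^{=\ell}\|_2^2 .
\]
Since $u^k\le k!\,e^u$ for $u\ge0$, we have $(\ell+2k)^k\le k!\,(3d^2)^k\,e^{2k/3}\,e^{\ell/(3d^2)}$. Hence by~\eqref{eq:Asmall},
\[
  \|W_j\|_2^2\le(k!)^2\bigl(6e^{8/3}d^2\bigr)^k\le(k!)^2(10d)^{2k}.
\]
As $\sqrt2\,(k+1)\le3^k$, the first term of~\eqref{eq:pointwise} has expectation at most $k!\,(40d)^k$ at $y=\by$. Adding the two bounds proves the lemma.
\end{proof}

\subsection{The Taylor argument}

Let $q=\sum_{j<k}t^jf^{=j}$. By~\eqref{eq:series} and Taylor's theorem,
\[
  \U_tf(y)=q(y)+\int_0^t\frac{(t-s)^{k-1}}{(k-1)!}\,\frac{\partial^k}{\partial s^k}\U_sf(y)\,ds .
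\]
The polynomial $q$ has degree less than $k$, mean $\E[f(\bx)]$, and norm $\|q\|_2\le\|f\|_2\le1$. So property~(i) of designs gives $|\E[q(\by)]-\E[f(\bx)]|\le2^{-k}$. By Lemma~\ref{lem:remainder}, at $y=\by$ the integral has expected magnitude at most
\[
  \frac{t^k}{k!}\cdot2\,k!\,(40d)^k=2\,(40dt)^k\le2\cdot2^{-k}.
\]
This establishes~\eqref{eq:goal} and completes the proof of Theorem~\ref{thm:onestep}.\qed

\section{Dimension reduction: Proof of Theorem~\ref{thm:reduce}}\label{sec:reduce}

We use the standard method of interpolating between the two distributions. Let $\deg p\le d$ and $\|p\|_2=1$. Take $\psi$ from Fact~\ref{fact:psi} with $k=2$ and $\tau=\tau_{\eps/4}$, and let $f=\psi\circ p$. By~\eqref{eq:mollify}, it suffices to show that $|\E[f(\bG\bu)]-\E[f(\bx)]|\le\eps/2$.

Fix a matrix $G$ for the moment, and for $0\le\theta\le\pi/2$ define
\[
  \bz=\cos\theta\cdot\bx+\sin\theta\cdot G\bu,\qquad\Phi_G(\theta)=\E_{\bx,\bu}[f(\bz)].
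\]
Then $\Phi_G'(\theta)=\E\ip{\nabla f(\bz)}{-\sin\theta\cdot\bx+\cos\theta\cdot G\bu}$. We integrate both terms by parts. For the first, \eqref{eq:ibp} gives $\E\ip{\nabla f(\bz)}{\bx}=\cos\theta\cdot\E[\tr\nabla^2f(\bz)]$. For the second, the divergence theorem on the sphere says that
\[
  (M-1)\E\ip{F(\bu)}{\bu}=\E\ip{\nabla F(\bu)}{I-\bu\bu^\top}
\]
for every $C^1$ map $F:\R^M\to\R^M$. We apply it to $F(u)=G^\top\nabla f(\cos\theta\cdot\bx+\sin\theta\cdot Gu)$, whose Jacobian at $\bu$ is $\sin\theta\cdot G^\top\nabla^2f(\bz)\,G$. Altogether,
\begin{equation}\label{eq:interp}
  \Phi_G'(\theta)=\sin\theta\cos\theta\cdot\E_{\bx,\bu}\ip{\nabla^2f(\bz)}{\Sigma-I},
  \qquad\text{where }\Sigma=\frac{G(I-\bu\bu^\top)G^\top}{M-1}.
\end{equation}

Now $\nabla^2f=\psi'(p)\,S_1+\psi''(p)\,S_2$, where $S_1=\nabla^2p$ and $S_2=\nabla p\,\nabla p^\top$. For fixed $\bx$ and $\bu$, the quantity $\ip{S_i(\bz)}{\Sigma-I}$ is a polynomial of degree at most $2d$ in the entries of $G$. So by property (ii), its second moment at $G=\bG$ is at most twice its second moment at a standard Gaussian matrix~$G$.

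For a Gaussian $G$ and fixed $\bu$, the vector $G\bu$ is independent of $G(I-\bu\bu^\top)$. Hence $\bz$ is a standard Gaussian vector independent of $\Sigma$. Moreover, $\Sigma$ is distributed as an average of $M-1$ independent matrices $\boldsymbol g\boldsymbol g^\top$ with $\boldsymbol g\sim\normal(0,1)^n$. For a fixed symmetric matrix $S$, the variable $\boldsymbol g^\top S\boldsymbol g$ has mean $\tr S$ and variance $2|S|^2$. Therefore
\[
  \E_{\bx,\bu,\bG}\bigl[\ip{S_i(\bz)}{\Sigma-I}^2\bigr]\le\frac{4\,\|S_i\|_2^2}{M-1}.
\]
By~\eqref{eq:dirichlet} and Theorem~\ref{thm:hyper}, $\|S_1\|_2\le d$ and $\|S_2\|_2=\|\nabla p\|_4^2\le3^{d-1}d$. Also $|\psi'|\le6/\tau$ and $|\psi''|\le36/\tau^2$. Substituting into~\eqref{eq:interp} and integrating over $\theta$, we get
\[
  \bigl|\E[f(\bG\bu)]-\E[f(\bx)]\bigr|\le\int_0^{\pi/2}\E_{\bG}|\Phi_{\bG}'(\theta)|\,d\theta=O\Bigl(\frac{3^d\,d}{\tau^2\sqrt M}\Bigr).
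\]
Since $\tau^{-2}=(4C_{\mathrm{CW}}d/\eps)^{2d}$, the right side is at most $\eps/2$ when $M\ge(Cd/\eps)^{6d}$ and $C$ is large enough.\qed

\appendix
\section{Omitted proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:design}]
We start in one dimension, using Gauss--Hermite quadrature \cite[Sec.~3.4]{Sze75}; compare~\cite{Kan14}. Let $\xi_0,\dots,\xi_m$ be the roots of $h_{m+1}$, and let $\omega_i=1/\sum_{j\le m}h_j(\xi_i)^2$. Then $\sum_i\omega_iq(\xi_i)=\E[q(\bx)]$ for every univariate $q$ of degree at most $2m+1$.

Choose $b=O(\log(2nm/\eta))$ so that $\theta=2^{-b}$ satisfies
\[
  \zeta:=4(m+1)\sqrt\theta\le\eta/(4n).
\]
By approximating the roots of $h_{m+1}$, we can compute in time $\poly(m,b)$:
\begin{itemize}
\item rationals $\xi_i'$ with $|h_j(\xi_i')-h_j(\xi_i)|\le\theta$ for all $j\le m$;
\item nonnegative multiples $\omega_i'$ of $\theta$ with $\omega_i-2\theta\le\omega_i'\le\omega_i$.
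\end{itemize}
Let $\bv$ equal $\xi_i'$ with probability $\omega_i'$, and equal $0$ with the remaining probability $\pi_0\le2(m+1)\theta$. It can be sampled from $b$ uniform bits.

Let $q$ be univariate, with $\deg q\le m$ and $\|q\|_2=1$. Then $|q(\xi_i')-q(\xi_i)|\le\sqrt{m+1}\,\theta$. Also $|q(0)|\le\sqrt{m+1}$, because $|h_j(0)|\le1$. Since $\sum_i\omega_iq(\xi_i)^2=1$, the triangle inequality and Cauchy--Schwarz give
\begin{align*}
  \E[q(\bv)^2]^{1/2}&\le1+\sqrt{m+1}\,\theta+\sqrt{\pi_0(m+1)}\le1+\zeta,\\
  \bigl|\E[q(\bv)]-\E[q(\bx)]\bigr|&\le\sqrt{m+1}\,\theta+\sqrt{\pi_0}+\pi_0\sqrt{m+1}\le\zeta .
\end{align*}
By duality, the second bound implies $\sum_{j=1}^m\E[h_j(\bv)]^2\le\zeta^2$.

Now let $\by$ have $2m$-wise independent coordinates, each distributed as $\bv$. As $2^b\ge n$, we can sample $\by$ from $2mb$ bits by evaluating a random polynomial of degree less than $2m$ over $\mathbb{F}_{2^b}$ at $n$ distinct points. Let $q$ be an $n$-variate polynomial of degree at most $m$. In computing $\E[q(\by)]$ and $\E[q(\by)^2]$, we may treat the coordinates as fully independent. Replacing them by Gaussians one at a time gives
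\[
  \E[q(\by)^2]\le(1+\zeta)^{2n}\|q\|_2^2\le(1+\eta)\|q\|_2^2,
\]
which is (ii). For (i), Cauchy--Schwarz gives
\[
  \bigl|\E[q(\by)]-\wh q(0)\bigr|^2\le\|q\|_2^2\sum_{0<|\alpha|\le m}\ \prod_{i=1}^n\E[h_{\alpha_i}(\bv)]^2\le\bigl((1+\zeta^2)^n-1\bigr)\|q\|_2^2\le\eta^2\|q\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:several}]
On $\{-1,0,1\}$, the indicators of the three points are $(\sigma^2-\sigma)/2$, $1-\sigma^2$ and $(\sigma^2+\sigma)/2$. The magnitudes of their coefficients sum to $4$. So every $F:\{-1,0,1\}^s\to[-1,1]$ can be written as $\sum_{\gamma\in\{0,1,2\}^s}c_\gamma\sigma^\gamma$ with $\sum_\gamma|c_\gamma|\le4^s$. Moreover, $\prod_i\sign(p_i)^{\gamma_i}=\sign(\prod_ip_i^{\gamma_i})$ is a PTF of degree at most $2sd$. Now apply Theorem~\ref{thm:main} with degree $2sd$ and error $4^{-s}\eps$.
\end{proof}

For completeness, we include the folklore lower bound.

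\begin{proposition}\label{prop:lower}
If a PRG with seed length $b$ $\eps$-fools degree-$d$ PTFs on $\R^n$, where $d\ge1$ and $0<\eps<1$, then $b\ge\log\binom{n+d}{d}\ge d\log(n/d)$ and $b\ge\log(1/\eps)-1$.
\end{proposition}

\begin{proof}
If $2^b<\binom{n+d}d$, then some nonzero polynomial $q$ of degree at most $d$ vanishes on every output. Replacing $q$ by $-q$ if necessary, assume $\E[\sign(q(\bx))]\ge0$. For $\theta>0$, the PTF $\sign(q-\theta)$ equals $-1$ on every output, while its Gaussian mean tends to $\E[\sign(q(\bx))]$ as $\theta\to0$. This contradicts $\eps<1$.

For the second bound, the mean of any PTF under the PRG is a multiple of $2^{-b}$, whereas some halfspace has Gaussian mean exactly $2^{-b-1}$.
\end{proof}

\end{document}
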